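# Nori's fundamental group scheme determines a projective hyperbolic curve in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ and $Y$ be smooth projective curves of genus at least 2 over an algebraically closed field of characteristic $p>0$. We prove that every isomorphism between their Nori fundamental group schemes is induced, up to conjugation, by a unique isomorphism $X\to Y$. In particular, the tensor category of essentially finite bundles determines the curve. The proof rests on two further results: Ax's theorem on formal subgroups of commutative algebraic groups holds in every characteristic, and every semistable bundle of slope at least $g-1$ becomes globally generated on a finite étale cover.

## 1. Introduction

A *curve* is smooth, projective and geometrically connected. A *cover* is a connected finite étale cover. Let $\mathrm{EF}(X)$ be the tensor category of essentially finite bundles on a curve $X$. Its Tannaka group at a rational point $x$ is Nori's fundamental group scheme $\Pi_X=\pi^N(X,x)$ [No].

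Otabe [O1] closed $\mathrm{EF}(X)$ under extensions and obtained a group scheme $\pi^{EN}(X)$. In characteristic 0 and genus at least 2, he showed that the étale fundamental group $\pi_1(X)$ acts faithfully on the unipotent part of $\pi^{EN}(X)$. In characteristic $p$ one has $\pi^{EN}(X)=\Pi_X$, and Hai and dos Santos [HdS] proved an analogous faithfulness theorem.

The basic question about these groups is how much of the curve they remember. In characteristic 0 they remember only the genus (§9). We show that in characteristic $p$ they remember the curve.

**Theorem A.** *Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X,Y$ be curves of genus at least 2 over $k$. The natural map*
$$\operatorname{Isom}_k(X,Y)\longrightarrow \operatorname{Isom}_k(\Pi_X,\Pi_Y)\big/\text{conjugation by }\Pi_Y(k)$$
*is bijective.*

In particular $\operatorname{Out}_k(\Pi_X)=\operatorname{Aut}_k(X)$ is finite. The $S$-fundamental group scheme also determines $X$, since its maximal profinite quotient is $\Pi_X$.

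**Corollary.** *Let $X,Y$ be curves of genus at least 2 over a perfect field $k$ of characteristic $p>0$. Every $k$-linear tensor equivalence $\mathrm{EF}(Y)\to\mathrm{EF}(X)$ is uniquely isomorphic to $f^*$ for a unique $k$-isomorphism $f:X\to Y$.*

### Previous results

Theorem A is the Isom form of Grothendieck's anabelian conjecture for $\Pi_X$, with no Galois action. Tamagawa [T1] conjectured that over $\overline{\mathbb F}_p$ the quotient $\pi_1(X)$ already determines the scheme $X$; see [HYZ] for a survey.

For projective curves, the strongest general result I know is Tamagawa's finiteness theorem [T2], which extends work of Raynaud [R3] and Pop–Saïdi [PS]. It says that only finitely many curves of genus at least 2 over $\overline{\mathbb F}_p$ have a given $\pi_1$, and hence a given $\Pi_X$. Otabe [O3] studied how the linearly reductive quotient of Nori's group varies with the curve, and recovered numerical invariants from it.

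To my knowledge it was not known that $\Pi_X$ determines $X$, even over $\overline{\mathbb F}_p$. Our proof uses the infinitesimal part of $\Pi_X$ in an essential way, and it does not settle Tamagawa's conjecture for $\pi_1$.

### The two ingredients

Formal completions are taken at the origin.

**Theorem B.** *Let $G$ be a smooth commutative algebraic group over an algebraically closed field of any characteristic. Let $H\subset\widehat G$ be a closed formal subgroup and $W\subset H$ an integral closed formal subscheme. Let $V$ be the Zariski closure of $W$, and $A$ the algebraic subgroup generated by $V$. Then*
$$\dim V-\dim W\ \ge\ \dim A-\dim(H\cap\widehat A).$$

In characteristic 0 this is Ax's theorem [Ax]. Kowalski [Ko, §1] asked whether Ax's theorem holds in characteristic $p$. He proved it under additional hypotheses, which do not cover, for example, formal isomorphisms between $\mathbb G_m$ and an ordinary elliptic curve. Theorem B answers his question in the setting stated: the formal subgroup he asks for is $H+\widehat A$.

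**Theorem C.** *Let $X$ be a curve of genus $g\ge2$ over an algebraically closed field. If every nonzero quotient bundle of a vector bundle $E$ has slope at least $g-1$, then $E$ becomes globally generated on some cover of $X$.*

This strengthens Raynaud's theorem [R2] that the bundle of locally exact differentials acquires a nonzero section on a cover. The proof uses his idea of pulling back along multiplication on the Jacobian.

### Outline

An isomorphism $\Pi_X\cong\Pi_Y$ gives an isomorphism of formal Jacobians that respects the germs of Raynaud's theta divisor at torsion points. Theorem B shows that it comes from a quasi-isogeny (§6). We bound the denominators of these quasi-isogenies in the tower of covers. This forces them to be scalar multiples of polarized isomorphisms, and Torelli's theorem gives $X\cong Y$ (§7). Finally, Theorem C shows that this isomorphism induces the given one on all of $\Pi_X$ (§8).

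The use of Raynaud's divisor and of covers of large gonality comes from [R3, PS, T2]. Section 6 is a formal-group counterpart of Zilber's reconstruction of a curve from its abstract Jacobian [Zi].

## 2. Facts about Nori's group scheme

Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$. In §§3–4 the characteristic is arbitrary. We write $F$ for the absolute Frobenius.

**(N1)** We have $\Pi_X(k)=\pi_1(X,x)$, and this is also the maximal pro-étale quotient of $\Pi_X$. Let $U\subset\pi_1(X,x)$ be open and normal, with pointed cover $X_U$. Then $\Pi_{X_U}$ is the inverse image of $U$ in $\Pi_X$ [EHS, §2]. Restriction of representations corresponds to pull-back of bundles, and conjugation by $\Pi_X(k)$ corresponds to deck transformations.

A torsor over $k$ under a profinite group scheme has a $k$-point, so all fibre functors on $\mathrm{EF}(X)$ are isomorphic. Thus $f:X\to Y$ induces $f_*:\Pi_X\to\Pi_Y$ up to conjugation.

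**(N2)** If $E$ corresponds to a representation $\rho$, then $F^{n*}E$ corresponds to the Frobenius twist $\rho^{(n)}$, whose matrix coefficients are the $p^n$-th powers of those of $\rho$. Since $\rho$ factors through a finite group scheme, $\rho^{(n)}$ factors through $\pi_1(X,x)$ for large $n$.

**(N3)** Essentially finite bundles are semistable of degree 0. The essentially finite line bundles are the torsion ones.

The category $\mathrm{EF}(X)$ is closed under extensions. Indeed, by (N2), an extension becomes unipotent after pull-back by a cover and a power of $F$. Unipotent bundles are essentially finite [No, Ch. IV, Prop. 3], so the extension is trivialized by a finite surjective morphism. It is therefore essentially finite [BdS]. Consequently
$$\operatorname{Ext}^1_{\Pi_X}(k,\rho)=H^1(X,E).$$

## 3. Proof of Theorem B

We may assume $d=\dim W>0$. The quotient $Q=\widehat A/(H\cap\widehat A)$ is a smooth formal group $\operatorname{Spf}k[[z_1,\dots,z_m]]$ with $m=\dim A-\dim(H\cap\widehat A)$. The projection $q:\widehat A\to Q$ is injective on coordinate rings [SGA3, VII$_B$]. Put $n=\dim V$. We must show that $m\le n-d$.

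The idea is to translate the germ of $V$ at its generic point to the origin and take its image in $Q$. We show that this image has dimension at most $n-d$, is defined over $k$, and is a subgroup. Sums of points of $A$ or $Q$ always refer to the group law.

**Step 0: parametrizing $W$.** Normalize the blow-up of the closed point of $\operatorname{Spec}\mathcal O(W)$. Choose a regular closed point on the exceptional divisor, with regular parameters $s_1,\dots,s_d$. Completing there gives an injective local homomorphism $\mathcal O(W)\to k[[s]]$. This is a point $\gamma(s)$ of $\widehat A$ with $q(\gamma)=0$. It gives an inclusion
$$K:=k(V)\subset L:=\operatorname{Frac}k[[s]].$$

Each $s_j$ lies in $\operatorname{Frac}\mathcal O(W)$, so it is a ratio of power series in the coordinates of $\gamma$. Hence the Jacobian matrix of $\gamma$ has rank $d$ over $L$. Choose a separating transcendence basis $x_1,\dots,x_n$ of $K/k$. The coordinates of $\gamma$ lie in $K$, so $(\partial x_i/\partial s_j)$ also has rank $d$.

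**Step 1: Taylor expansions.** Let $t=(t_1,\dots,t_n)$. Let $\tau_t:K\to K[[t]]$ be the unique $k$-algebra homomorphism that is the identity modulo $(t)$ and sends $x_i$ to $x_i+t_i$. Let $v\in A(K)$ be the generic point of $V$, and put
$$P(t)=q(\tau_tv-v).$$
This is an $m$-tuple of series in $K[[t]]$ without constant term.

Let $\sigma$ be the continuous endomorphism of $K[[t,t']]$ that fixes the variables and acts on $K$ by $\tau_t$. It is an automorphism, because it is the identity on the associated graded ring. By uniqueness, $\sigma\tau_{t'}=\tau_{t+t'}$. Therefore
$$\sigma P(t')=P(t+t')-P(t).\tag{1}$$

Let $\delta:L\to L[[y_1,\dots,y_d]]$ be the expansion $s\mapsto s+y$, and put $\xi_i=\delta x_i-x_i$. By uniqueness again, $\delta|_K=\tau_\xi$. So
$$P(\xi)=q\bigl(\gamma(s+y)-\gamma(s)\bigr)=0.\tag{2}$$

The linear part of $\xi$ has rank $d$. By (2), the substitution $t\mapsto\xi$ thus defines a surjection $L[[t]]/(P)\to L[[y]]$. Hence
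$$e:=\dim K[[t]]/(P)\ \ge\ d.$$

Let $I$ be the kernel of the map $K[[z]]\to K[[t]]$, $z\mapsto P(t)$.

**Step 2: $\dim K[[z]]/I\le n-e$.** Choose independent linear forms $w_1(t),\dots,w_e(t)$ that form a system of parameters of $K[[t]]/(P)$. The ring $S=K[[t]]/(w)$ has dimension $n-e$ and is finite over $K[[z]]$. It suffices to show that $\ker(K[[z]]\to S)\subset I$.

Since $\sigma$ is an automorphism, $K[[t,t']]/(\sigma P(t'))$ has dimension $n+e$. So
$$C=K[[t,t']]/\bigl(\sigma P(t'),\,w(t)\bigr)$$
has dimension at least $n$. By (1), $P(t+t')=P(t)$ in $C$. Hence $C/(t+t')$ is a quotient of $K[[t]]/(P,w)$ and has finite length.

The $K$-algebra map $K[[t'']]\to C$, $t''\mapsto t+t'$, is therefore finite. It is injective because $\dim C\ge n$. If $h\in K[[z]]$ vanishes in $S$, then $h(P(t+t'))=h(P(t))=0$ in $C$. So $h(P(t''))=0$, that is, $h\in I$.

**Step 3: $I$ is defined over $k$.** Let $I_L$ be the kernel of $L[[z]]\to L[[t]]$, $z\mapsto P(t)$. A superscript $\delta$ means that $\delta$ is applied to coefficients. By (1) and (2), $P^\delta(t)=P(\xi+t)$.

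For $h\in I_L$ this gives $h^\delta(P(\xi+t))=0$. Substituting $t-\xi$ for $t$ gives $h^\delta(P(t))=0$. Thus every coefficient of $h^\delta$, viewed as a series in $y$, lies in $I_L$.

Enumerate the monomials in $z$ by nondecreasing degree. Let $\Sigma$ be the set of lowest monomials of nonzero elements of $I_L$. The ideal $I_L$ is closed. So for each $\beta\in\Sigma$ there is a unique $h_\beta\in I_L$ with coefficient 1 at $\beta$ and coefficient 0 at the other members of $\Sigma$. The $h_\beta$ form a topological basis of $I_L$.

The $y$-coefficients of $h_\beta^\delta-h_\beta$ lie in $I_L$ and involve no monomial of $\Sigma$, so they vanish. Hence the coefficients of $h_\beta$ are fixed by $\delta$. If $a/b\in L$ is fixed by $\delta$, then $a(s')b(s)=a(s)b(s')$ in $k[[s,s']]$, which forces $a/b\in k$. So $h_\beta\in k[[z]]$, and
$$I=I_0K[[z]],\qquad\text{where } I_0=I\cap k[[z]].$$

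**Step 4: $I=0$.** Let $Z\subset Q$ be the formal subscheme defined by $I_0$. For $h\in I_0$, apply $\sigma$ to $h(P(t'))=0$. Using (1) and changing variables, we get
$$h\bigl(P(t')-P(t)\bigr)=0.$$
The completed tensor square of the injection $K[[z]]/I\to K[[t]]$ is injective. So $Z$ is stable under subtraction, and is a formal subgroup.

The variety $V$ is irreducible and contains 0. Hence the sum map $V^N\to A$ is dominant for some $N$. Let $K'=k(V^N)$, and let $(v_1,\dots,v_N)\in V^N(K')$ be the generic point. The sum map is flat at this point, so it is injective on completed local rings.

Equivalently, no nonzero function on $\widehat A$ vanishes at the point $\sum_j(\tau_{t^{(j)}}v_j-v_j)$, where the $t^{(j)}$ are independent sets of variables. The image of this point under $q$ is a sum of points of $Z$, so it lies in $Z$. Thus $q^*I_0=0$, and $I=0$.

Steps 1, 2 and 4 give $m\le n-e\le n-d$. ∎

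## 4. Proof of Theorem C

The hypothesis on $E$ is preserved by covers, because semistability is preserved and both slopes and $g-1$ are multiplied by the degree.

In characteristic $p$, some cyclic cover of $X$ has positive $p$-rank [R1, §4.3]. So $X$ has a cover of degree divisible by $p$. We replace $X$ by it. Then $X$ and all its covers have genus congruent to 1 modulo $p$. Thus, in any characteristic, we may assume that the genus of every cover is invertible in $k$. We omit pull-backs to covers from the notation.

**Lemma 4.1.** *Let $N$ be a line bundle of degree $d>0$, and let $0\to\mathcal O^a\to M\to\mathcal O^b\to0$ be exact. Then $M\otimes N$ is globally generated on a cover.*

*Proof.* Embed $X$ in its Jacobian $(J,\theta)$. Restriction to $X$ is an isomorphism on $H^1(\mathcal O)$ and on $\operatorname{Pic}^0$. So $M$ is the restriction of an extension $\widetilde M$ of $\mathcal O_J^b$ by $\mathcal O_J^a$. Also $N^g$ is the restriction of a line bundle $L$ of class $d\theta$.

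As $\operatorname{Pic}^0(J)$ is divisible, $[g]^*L\cong\mathcal A^g$ for a line bundle $\mathcal A$ of class $gd\,\theta$. Since $gd\ge2$, the bundle $\mathcal A$ is globally generated, and $H^1(J,\mathcal A)=0$. Hence $[g]^*\widetilde M\otimes\mathcal A$ is globally generated.

A connected component of $[g]^{-1}(X)$ is a cover of $X$. On it, $\mathcal A$ and $N$ differ by a $g$-torsion line bundle, which a further cover trivializes. ∎

Call a bundle *positive* if, on some cover, it is a quotient of $N^{\oplus m}$ for a line bundle $N$ of positive degree. By Lemma 4.1, a positive bundle is globally generated on a cover.

**Lemma 4.2.** *An extension of positive bundles is positive.*

*Proof.* Let $0\to E_1\to E\to E_2\to0$ be such an extension. After passing to a cover, $E_i$ is a quotient of a sum of copies of a line bundle $N_i$ of degree at least 3. Choose a line bundle $P$ of degree 1. By Lemma 4.1 applied to $N_i\otimes P^{-2}$, both bundles $E_i\otimes P^{-2}$ are globally generated on a further cover.

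Choose surjections $\mathcal O^a\to E_1\otimes P^{-2}$ and $\mathcal O^b\to E_2\otimes P^{-2}$. Pull the extension class back along the second. Then lift it along the first, which is possible because $H^1$ is right exact on a curve. This exhibits $E\otimes P^{-2}$ as a quotient of an extension $M$ of $\mathcal O^b$ by $\mathcal O^a$.

By Lemma 4.1, $M\otimes P$ is globally generated on a further cover. There $E$ is a quotient of a sum of copies of $P$. ∎

We now show by induction on the rank $r$ that a bundle $E$ as in Theorem C is positive. Pass to a cover with $g>r$.

Suppose that $H^0(E\otimes L)=0$ for every line bundle $L$ of degree $-1$. Since $\chi(E\otimes L)\ge-r$, the spaces $H^1(E\otimes L)$ form a vector bundle of rank at most $r$ on $\operatorname{Pic}^{-1}(X)$. By Grothendieck–Riemann–Roch, for a normalized Poincaré bundle, its total Chern class is numerically $\exp(r\theta)$. So its $g$-th Chern class is nonzero. This contradicts $r<g$.

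Therefore $E$ has a line subbundle $N$ of positive degree. The quotient $E/N$ satisfies the hypothesis of the theorem, so it is positive by induction. Lemma 4.2 finishes the proof. ∎

## 5. Raynaud's theta divisor

Let $X$ have genus $g\ge2$ and Jacobian $(J,\theta)$. Put $\mathcal B=F_*\mathcal O_X/\mathcal O_X$. This bundle has rank $p-1$ and slope $g-1$, and its formation commutes with étale pull-back.

Let $\mathcal L$ be a Poincaré bundle on $X\times J$. Let $\Theta\subset J$ be the subscheme defined by the zeroth Fitting ideal of $R^1\mathrm{pr}_{J*}(\mathcal B\otimes\mathcal L)$. Raynaud proved that $\Theta$ is an effective divisor algebraically equivalent to $(p-1)\theta$ ([R1, Thm. 4.1.1]; see also [To, §1]).

For a divisor $D$ on $J$, let $\lambda_D:J\to J^\vee$ be the associated homomorphism, and put $\alpha_D=\lambda_\theta^{-1}\lambda_D$. If $D$ is effective, the eigenvalues of $\alpha_D$ are real and nonnegative [Mu, §21]. Applying this also to $\Theta-D$, we get
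$$0\le D\le\Theta\quad\Longrightarrow\quad\text{all eigenvalues of }\alpha_D\text{ lie in }[0,p-1].\tag{3}$$

Let $\Theta^0\le\Theta$ be the sum, with multiplicities, of the components of $\Theta$ that meet $J[p](k)$.

**Lemma 5.1.** *The divisor $\Theta^0$ is ample.*

*Proof.* Let $\mathcal K\subset J$ be the kernel of the Verschiebung, that is, of pull-back by the $k$-linear Frobenius. It has order $p^g$, and $\mathcal K(k)=J[p](k)$. We first recall why $\Theta\cap\mathcal K$ has length $p^g-1$. This is Raynaud's "Dirac property" [R1, To].

Work over $R=\mathcal O_{J,a}$ with $a\in\mathcal K(k)$. We have
$$H^1(\mathcal B\otimes\mathcal L)=\operatorname{coker}\bigl(H^1(\mathcal L)\to H^1(F_*\mathcal O\otimes\mathcal L)\bigr).$$
The complex $R\Gamma(F_*\mathcal O\otimes\mathcal L)$ is represented by $R\xrightarrow{y}R^g$, where the entries of $y$ generate the ideal of $\mathcal K$.

If $a\ne0$, then $H^1(\mathcal L)$ is free of rank $g-1$. So $\Theta$ is defined by a determinant with $y$ as a column, and it contains $\mathcal K$ near $a$.

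If $a=0$, then $R\Gamma(\mathcal L)$ is represented by $R\xrightarrow{x}R^g$, with $x$ a regular system of parameters. The map of complexes is an isomorphism in degree 0, so it is given by a matrix $M$ with $Mx=y$. Then $\Theta$ is defined by $\det M$, which generates the one-dimensional socle of the complete intersection $R/(y)$ [BH, §2.3]. This proves the length formula.

If $\Theta^0$ were not ample, it would be stable under a nonzero abelian subvariety $C$ [Mu, §6], and hence pulled back from $J/C$. The Verschiebung kernel of $C$, of order $p^{\dim C}$, would then act freely on $\Theta^0\cap\mathcal K=\Theta\cap\mathcal K$. But $p$ does not divide $p^g-1$. ∎

**Lemma 5.2.** *If $X$ has gonality greater than $2(p-1)$, then no component of $\Theta$ is a translate of an abelian subvariety.*

*Proof.* Suppose a component $D$ is a translate of an abelian subvariety $C$. Let $f:X\to J/C$ be the induced nonconstant map to an elliptic curve. Then $\alpha_D=f^*f_*$, which has $\deg f$ as an eigenvalue. By (3), $\deg f\le p-1$. So the gonality of $X$ is at most $2(p-1)$. ∎

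Call a curve *good* if it is non-ordinary and has gonality greater than $2(p-1)$. The next lemma is known from [R2, T2]; we include a proof.

**Lemma 5.3.** *Every curve of genus at least 2 has a good Galois cover. Covers of good curves are good.*

*Proof.* Non-ordinarity passes to covers. Gonality cannot decrease in a cover: if $h$ is a nonconstant function upstairs and $c\in k$ is general, the norm of $h-c$ is nonconstant of degree at most $\deg h$. So it suffices to achieve the two conditions separately.

The bundle $\mathcal B$ is semistable because $\Theta\neq J$. By Theorem C, some cover has $H^0(\mathcal B)\ne0$. This space is the kernel of Frobenius on $H^1(\mathcal O)$, so that cover is non-ordinary.

Next take a Galois cover $X'$ with group $\Gamma=(\mathbb Z/\ell)^3$, where $\ell\ne p$ is a large prime. Suppose $h\in k(X')$ is nonconstant of degree at most $d=2(p-1)$. The field $L$ generated by the $\Gamma$-conjugates of $h$ is generated by at most $1+\log_2d$ of them. By Castelnuovo's inequality its genus is bounded in terms of $d$. For $\ell>d$, the group $\Gamma$ acts faithfully on $L$, since $[k(X'):L]\le d$.

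This is impossible for large $\ell$. The group $\Gamma$ does not act faithfully on a curve of genus 0 or 1, and in higher genus the Hurwitz formula bounds $\ell$ in terms of the genus. ∎

**Lemma 5.4.** *For nonzero $E\in\mathrm{EF}(X)$ and $n\ge1$, the bundle $F^n_*F^{n*}E/E$ is semistable of slope $g-1$.*

*Proof.* It has a filtration with quotients $F^i_*(\mathcal B\otimes F^{i*}E)$ for $0\le i<n$. The functor $F_*$ preserves Euler characteristics, and it preserves semistability [MP]. So it suffices to show that $\mathcal B\otimes E$ is semistable for every $E\in\mathrm{EF}(X)$. We follow the method of [Jo, Su].

The powers of the diagonal ideal give a descending filtration of $F^*(\mathcal B\otimes E)$ with quotients $\mathrm{gr}^i=\omega^i\otimes F^*E$ for $1\le i\le p-1$. The canonical connection induces isomorphisms $\mathrm{gr}^i\to\mathrm{gr}^{i-1}\otimes\omega$ for $i\ge2$.

Let $S\subset\mathcal B\otimes E$ be a subsheaf. Then $F^*S$ is horizontal, so the ranks $r_i$ of its graded pieces are nonincreasing. Since $F^*E$ is semistable of degree 0,
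$$p\deg S\le(2g-2)\sum_i i\,r_i\le(2g-2)\,\frac p2\,\operatorname{rk}S.$$
Thus $S$ has slope at most $g-1$. ∎

## 6. From the group scheme to a quasi-isogeny

Fix an isomorphism $\phi:\Pi_X\to\Pi_Y$, and let $\Phi:\mathrm{EF}(Y)\to\mathrm{EF}(X)$ be the induced tensor equivalence. The curves have the same genus $g$, as one sees from the abelianizations of their étale fundamental groups.

**Proposition 6.1.** *The functor $\Phi$ induces isomorphisms*
$$\psi:J_Y(k)_{\rm tors}\to J_X(k)_{\rm tors},\qquad \widehat\psi:\widehat J_Y\to\widehat J_X.$$
*For every torsion point $a$, the map $\widehat\psi$ carries the completion of $\Theta_Y-a$ onto the completion of $\Theta_X-\psi(a)$. The tangent map of $\widehat\psi$ is the map induced by $\Phi$ on $\operatorname{Ext}^1(\mathcal O,\mathcal O)$.*

*Proof.* Let $R$ be a finite local $k$-algebra, and let $L$ be a line bundle on $Y_R$ whose reduction is torsion. By (N3), we may regard $L$ as an object of $\mathrm{EF}(Y)$ with an action of $R$.

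Since $\Phi$ is exact, $\Phi(L)\otimes_RM=\Phi(L\otimes_RM)$ for every finite $R$-module $M$. So $\Phi(L)$ is $R$-flat and its reduction is a torsion line bundle. Hence it is a line bundle on $X_R$.

This construction commutes with base change in $R$ and with $\otimes_R$, and $\Phi^{-1}$ provides an inverse. Taking $R=k$ gives $\psi$. Taking bundles with trivial reduction gives $\widehat\psi$. Taking $R=k[\varepsilon]$ identifies the tangent map.

For essentially finite $E$ we have, functorially in $E$,
$$H^1(\mathcal B\otimes E)=\operatorname{coker}\bigl(F^*:\operatorname{Ext}^1(\mathcal O,E)\to\operatorname{Ext}^1(\mathcal O,F^*E)\bigr).$$
By (N2) and (N3), the right side depends only on the group scheme and the representation. So $H^1(Y,\mathcal B_Y\otimes L)\cong H^1(X,\mathcal B_X\otimes\Phi L)$ as $R$-modules. Their Fitting ideals agree. Hence $L\in\Theta_Y(R)$ if and only if $\Phi L\in\Theta_X(R)$. ∎

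Let $\mathcal D_X$ be the finite set of prime divisors $D-a$, where $D$ is a component of $\Theta_X$ and $a\in D\cap J_X[p](k)$. Up to translation, these are exactly the components of $\Theta^0_X$. Define $\mathcal D_Y$ in the same way.

Let $H$ be the graph of $\widehat\psi$, and let $A\subset J_Y\times J_X$ be its Zariski closure. The closure of a smooth formal subgroup is an abelian subvariety, because $\mathcal O(H)\otimes\mathcal O(H)$ injects into $\mathcal O(H)\widehat\otimes\mathcal O(H)$. The projections $p_Y:A\to J_Y$ and $p_X:A\to J_X$ are surjective.

**Proposition 6.2.** *Suppose that $Y$ is good. Then $\widehat A=H$, so $p_Y$ and $p_X$ are étale isogenies. For each $D_X\in\mathcal D_X$ there is a prime divisor $\Delta\subset A$ with $p_X(\Delta)=D_X$ and $p_Y(\Delta)\in\mathcal D_Y$.*

*Proof.* Let $W$ be a reduced irreducible component of the inverse image of $D_X$ in $\operatorname{Spec}\mathcal O(H)$. It has dimension $g-1$. By Proposition 6.1, it is also a component of the inverse image of some $D_Y\in\mathcal D_Y$. Let $\Delta\subset A$ be its Zariski closure. By flatness of completion, $p_X(\Delta)=D_X$ and $p_Y(\Delta)=D_Y$.

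We claim that $\Delta$ generates $A$. Suppose it generates $A'\ne A$. Then $H\cap\widehat{A'}$ is a proper formal subgroup of $H$ containing $W$. As $k$ is perfect, its reduction is a smooth formal subgroup [De, Ch. II]. By dimension this reduction equals $W$. Then $D_Y$ is the closure of a smooth formal subgroup, hence an abelian subvariety. This contradicts Lemma 5.2.

Theorem B now gives
$$\dim\Delta\ge(g-1)+\dim A-g=\dim A-1.$$
So $\Delta$ is a prime divisor, and it is a component of $p_Y^{-1}(D_Y)$. It is therefore stable under the abelian variety $N=(\ker p_Y)^0_{\rm red}$. It follows that $D_X$ is stable under $p_X(N)\cong N$.

This holds for every $D_X\in\mathcal D_X$. Since $\Theta^0_X$ is ample, $N=0$. Thus $\dim A=g$ and $\widehat A=H$. ∎

For good $Y$ we obtain a quasi-isogeny
$$u=p_Xp_Y^{-1}\in\operatorname{Hom}(J_Y,J_X)\otimes\mathbb Q$$
that induces $\widehat\psi$ on formal groups.

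By (N1), all these constructions apply to Galois covers of $X$ and $Y$ that correspond under $\phi$. The maps $\psi$ and $\widehat\psi$ commute with pull-back and with deck transformations. Taking closures of graphs shows that the maps $u$ do too.

## 7. From quasi-isogenies to curves

In Lemma 7.1 and Propositions 7.2 and 7.3 we assume that $Y$ is good. So far, $u$ is related to $\phi$ only through formal groups. To relate them on torsion points, we need a bound that is independent of the genus.

**Lemma 7.1.** *If $(0,t)\in A(k)$, then $((p-1)^2)!\cdot t$ stabilizes $\Theta^0_X$.*

*Proof.* Let $\Delta$ be as in Proposition 6.2, and let $m$ be the size of its orbit under $\ker p_Y$. It suffices to show that $m\le(p-1)^2$ for each such $\Delta$.

Put $D=p_Y(\Delta)$, and let $S\subset A$ be the reduced stabilizer of $\Delta$. Consider the induced map
$$\bar p:\ \bar A=A/S\longrightarrow\bar J=J_Y/p_Y(S).$$
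It is an étale isogeny of degree $m$. The divisors $\Delta$ and $D$ are pull-backs of prime divisors $\bar\Delta$ and $\bar D$. The divisor $\bar\Delta$ is ample, since its stabilizer is finite. Moreover $h=\dim\bar A\ge2$, since $D$ is not a translate of an abelian subvariety.

The divisor $\bar p^*\bar D$ is the sum of $m$ translates of $\bar\Delta$. So $\bar D$ is ample, and Riemann–Roch gives $m\chi(\bar D)=m^h\chi(\bar\Delta)$. Hence
$$m^{h-1}\le\chi(\bar D).$$

Let $r:J_Y\to\bar J$ be the projection. Then $\alpha_D=\lambda_\theta^{-1}r^\vee\lambda_{\bar D}\,r$. The endomorphism $\beta=(r\lambda_\theta^{-1}r^\vee)\lambda_{\bar D}$ of $\bar J$ is a composite of two polarizations, so it is an isogeny. Its eigenvalues are the nonzero eigenvalues of $\alpha_D$. By (3),
$$\chi(\bar D)^2=\deg\lambda_{\bar D}\le\deg\beta\le(p-1)^{2h}.$$
Thus $m\le(p-1)^{h/(h-1)}\le(p-1)^2$. ∎

Write $T_\ell$ for the Tate module and $V_\ell=T_\ell\otimes\mathbb Q$.

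**Proposition 7.2.** *For each prime $\ell\ne p$ there is $c_\ell\in\mathbb Q_\ell^\times$ such that $u=c_\ell\psi$ on $V_\ell J_Y$.*

*Proof.* Put $C=((p-1)^2)!\cdot((p-1)^{2g})!$. We show that $C\psi^{-1}u$ preserves every lattice $\Lambda\supset T_\ell J_Y$.

The finite subgroup $\Lambda/T_\ell J_Y\subset J_Y(k)$ defines an abelian cover $b:Y'\to Y$, for which it is the kernel of $b^*$. Let $a:X'\to X$ be the corresponding cover, with Galois group $\Gamma$. Then
$$\Lambda=(b^*)^{-1}T_\ell J_{Y'},\qquad\psi\Lambda=(a^*)^{-1}T_\ell J_{X'}.$$
The curve $Y'$ is good. Let $A'\subset J_{Y'}\times J_{X'}$ be the abelian variety attached to it in §6.

Take $z\in\Lambda$. Since $u$ commutes with pull-back, $(b^*z,a^*uz)\in V_\ell A'$. The image of this vector in $A'[\ell^\infty](k)$ has the form $(0,t)$, where $t$ lies in the $g$-dimensional abelian subvariety $a^*J_X$. By Lemma 7.1, the point $((p-1)^2)!\cdot t$ is killed by $\alpha=\alpha_{\Theta^0_{X'}}$.

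The endomorphism $\alpha$ is an isogeny by Lemma 5.1. It commutes with $\Gamma$, because $\Gamma$ preserves both $\Theta^0_{X'}$ and the principal polarization. So it preserves $a^*J_X$, which is the image of $\sum_{\gamma\in\Gamma}\gamma^*$. By (3), its restriction to $a^*J_X$ has degree at most $(p-1)^{2g}$. Hence $Ct=0$. This says that $Cuz\in\psi\Lambda$.

By scaling, $C\psi^{-1}u$ preserves every lattice in $V_\ell J_Y$. So for every vector $z$ it preserves
$$\mathbb Z_\ell z=\bigcap_n(\mathbb Z_\ell z+\ell^nT_\ell J_Y).$$
It is therefore a scalar. ∎

Since $u$ is a quasi-isogeny, almost all $c_\ell$ are units. Put
$$c=\prod_{\ell\ne p}\ell^{\operatorname{ord}_\ell(c_\ell)},\qquad v=u/c.$$

**Proposition 7.3.** *The map $v:J_Y\to J_X$ is an isomorphism of principally polarized abelian varieties.*

*Proof.* By construction, $v$ is an isomorphism on formal groups and on $T_\ell$ for every $\ell\ne p$.

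On $T_\ell J_Y=H^1(\pi_1(Y),\mathbb Z_\ell(1))$, the map $\psi$ is $\phi^*$. A curve of positive genus is an étale $K(\pi,1)$, and the Weil pairing is the cup product into a free module of rank one. So $\psi$ preserves the Weil pairing up to an $\ell$-adic unit, and so does $v$.

Let $v^\dagger$ be the adjoint of $v$ for the principal polarizations. Then $v^\dagger v$ acts on each $T_\ell J_Y$ as a unit scalar. Its trace is rational and positive, so $v^\dagger v=p^r$ for some $r\in\mathbb Z$.

The $p$-divisible groups split into multiplicative, local-local and étale parts. The map $v$ is an isomorphism on the first two. By duality, $v^\dagger$ is an isomorphism on the last two. The local-local part is nonzero because $Y$ is non-ordinary. Hence $r=0$.

Now $v=(v^\dagger)^{-1}$ is an isomorphism on the étale part as well. So $v$ and $v^{-1}$ are integral at every prime, and $v^\dagger v=1$. ∎

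We now drop the assumption that $Y$ is good. For an open normal subgroup $U\subset\pi_1(X)$, let $Y_U$ denote the cover attached to $\phi(U)$.

**Proposition 7.4.** *There are an isomorphism $f:X\to Y$ and a representative $f_*:\Pi_X\to\Pi_Y$ such that $\eta=f_*^{-1}\phi$ has the following properties:*

1. *$\eta$ induces the identity on $\pi_1(X)$;*
2. *for all sufficiently small $U$, it acts on $\operatorname{Ext}^1_{\Pi_{X_U}}(k,k)=H^1(X_U,\mathcal O)$ by a scalar in $\mathbb F_p^\times$.*

*Proof.* By Lemma 5.3, $Y_U$ is good for all sufficiently small $U$. For these $U$ we obtain $u_U=c\,v_U$ as above. The scalars $c_\ell$, and hence $c$, do not depend on $U$, because pull-back is injective on $V_\ell$. So the $v_U$ commute with pull-back and with deck transformations.

A good curve is not hyperelliptic. The strong Torelli theorem [Mi, §12] therefore gives a unique pair consisting of a sign $\epsilon_U$ and an isomorphism $f_U:X_U\to Y_U$ with $v_U=\epsilon_Uf_U^*$.

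Uniqueness implies that $f_U\gamma=\phi(\gamma)f_U$ for all $\gamma\in\pi_1(X)$. So for $U'\subset U$, the map $f_{U'}$ descends to an isomorphism $X_U\to Y_U$. By uniqueness again, this isomorphism is $f_U$.

The $f_U$ thus define a $\phi$-equivariant isomorphism of universal pro-étale covers. It lies over an isomorphism $f:X\to Y$. Take the representative $f_*$ determined by this lift. Then (1) holds.

On $H^1(Y_U,\mathcal O)$, the map $f_*$ induces $f_U^*$. By Proposition 6.1, $\phi$ induces the tangent map of $u_U$, which is $\epsilon_Uc\,f_U^*$. This gives (2). ∎

## 8. Proof of Theorem A

It remains to control $\eta$ on the nonabelian infinitesimal part of $\Pi_X$.

**Proposition 8.1.** *An automorphism $\eta$ of $\Pi_X$ with the two properties of Proposition 7.4 is the identity.*

*Proof.* Let $\rho$ be a representation of $\Pi_X$ on a finite-dimensional space $W$, and put $\rho'=\rho\eta$. We show that $\rho'=\rho$. Let $E$ and $E'$ be the corresponding bundles. Both have fibre $W$ at $x$.

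Choose $n\ge1$ such that $\rho^{(n)}$ factors through $\pi_1(X)$. By the first property, $\rho'^{(n)}=\rho^{(n)}$. This gives an identification $F^{n*}E=F^{n*}E'=:M$ that is the identity on the fibre at $x$. By adjunction we get inclusions
$$j:E\to F^n_*M,\qquad j':E'\to F^n_*M.$$
Let $\mathcal Q=\operatorname{coker}j$, and let $\kappa:E'\to\mathcal Q$ be the map induced by $j'$. We claim that $\kappa=0$.

By Lemma 5.4, $\mathcal Q^\vee\otimes\omega$ is semistable of slope $g-1$. By Theorem C, we can choose $U$ so small that this bundle is globally generated on $X_U$. We may also assume that $\rho^{(n)}$ is trivial on $\Pi_{X_U}$ and that the second property holds for $U$.

Restriction along $\eta$ commutes with Frobenius twist. By (N3) we get a commutative diagram
$$\begin{array}{ccc}
H^1(X_U,E)&\xrightarrow{\ j\ }&H^1(X_U,M)\\[2pt]
\big\downarrow{\scriptstyle\eta^*}&&\big\downarrow{\scriptstyle\eta^*}\\[2pt]
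H^1(X_U,E')&\xrightarrow{\ j'\ }&H^1(X_U,M).
\end{array}$$
The left arrow is bijective. The right arrow is multiplication by an element of $\mathbb F_p^\times$, because $M$ corresponds to a trivial representation of $\Pi_{X_U}$. So the two horizontal maps have the same image.

The functor $F^n_*$ commutes with étale pull-back. Hence $\kappa$ induces the zero map $H^1(X_U,E')\to H^1(X_U,\mathcal Q)$. By Serre duality, the map
$$H^0(X_U,\mathcal Q^\vee\otimes\omega)\longrightarrow H^0(X_U,E'^\vee\otimes\omega)$$
is zero. Global generation now gives $\kappa=0$.

So $j'=j\circ a$ for some $a:E'\to E$. By adjunction, $F^{n*}a=\mathrm{id}_M$. The fibre $a_x\in\operatorname{End}(W)$ has Frobenius twist equal to the identity, so $a_x=\mathrm{id}_W$. Since $a_x$ intertwines $\rho'$ and $\rho$, we get $\rho'=\rho$. ∎

*Proof of Theorem A.* Surjectivity follows from Propositions 7.4 and 8.1.

For injectivity, suppose that $f_*$ and $f'_*$ are conjugate. Then $f^{-1}f'$ acts trivially on $T_\ell J_X$. The automorphism group of a curve of genus at least 2 acts faithfully on this module, so $f=f'$. ∎

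*Proof of the Corollary.* First let $k$ be algebraically closed. By (N1), a tensor equivalence comes from an isomorphism of group schemes. By Theorem A it is isomorphic to $f^*$ for a unique $f$.

A tensor automorphism of $f^*$ is given by a central element of $\pi_1(Y)$. Such an element acts trivially on the Tate module of every Galois cover. It therefore acts trivially on every Galois cover, and is trivial. So the isomorphism with $f^*$ is unique.

Now let $k$ be perfect. The Nori gerbe commutes with separable algebraic extension of the base field [BV, §6]. So the given equivalence extends to a Galois-equivariant equivalence over $\bar k$. By the two uniqueness statements, both $f$ and the isomorphism of functors are Galois invariant. They descend to $k$. ∎

## 9. The hypotheses are necessary

**Genus one.** For an elliptic curve $E$ one has $\Pi_E=\varprojlim E[n]$. Over an algebraically closed field of characteristic $p$, this depends only on whether $E$ is ordinary or supersingular.

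**Characteristic zero.** Over an algebraically closed field of characteristic 0, $\Pi_X=\pi_1(X)$ depends only on the genus $g\ge2$. So does Otabe's larger group.

Indeed, by [O1, §4], $\pi^{EN}(X)=\pi^E\rtimes\pi_1(X)$ with $\pi^E=\varprojlim_U\pi^{\rm uni}(X_U)$. Each $\pi^{\rm uni}(X_U)$ is free pro-unipotent [No, Ch. IV]. Hence $H^2(\pi^E,k)=0$, and $\pi^E$ is free.

Since $\pi_1(X)$ is linearly reductive, $\operatorname{Lie}\pi^E$ is equivariantly the free pro-nilpotent Lie algebra on the dual of $\varinjlim_UH^1(X_U,\mathcal O)$. By the Chevalley–Weil formula (compare [O2]), this module is the sum of one trivial representation and $g-1$ copies of the regular representation. So $\pi^{EN}(X)$ depends only on $g$.

Thus, over an algebraically closed field, $\pi^{EN}$ determines curves of genus at least 2 if and only if the characteristic is positive.
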